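\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\res}{f^{\mathrm{res}}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Loss of energy for the cubic NLS]{Loss of energy at the first singular time for the defocusing cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge7$ we construct a smooth finite energy solution of the defocusing cubic Schr\"odinger equation on $\R^d$ that concentrates an arbitrarily large fraction of its energy on a set of codimension five in finite time. All weak solutions with the same datum that obey the energy inequality lose this fraction at that time. Consequently some finite energy data admit no global energy conserving solution.
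\end{abstract}

\maketitle

\section{Introduction}

This paper concerns conservation of energy for the equation
\begin{equation}\label{nls}
iu_t+\Delta u=f(u),\qquad f(u)=|u|^2u,
\end{equation}
on $\R^d$. The energy is
$$
E(u)=\int_{\R^d}\mathcal E(u),\qquad \mathcal E(u)=\tfrac12|\nabla u|^2+\tfrac14|u|^4 .
$$
A weak solution on an interval $I$ is a bounded, weakly continuous map $u:I\to H^1\cap L^4$ that satisfies \eqref{nls} in the sense of distributions. The compactness method of Segal \cite{Seg} and Lions \cite{Lions} works in all dimensions. By a theorem of Ginibre and Velo \cite{GV} (see also \cite[\S9.4]{Caz}), every $u_0\in H^1\cap L^4$ is the initial value of a weak solution on $[0,\infty)$ with
\begin{equation}\label{ei}
E(u(t))\le E(u_0)\quad\text{for all } t .
\end{equation}

For $d\le4$ there is always a global solution with equality in \eqref{ei}, see \cite{GV,RV}. In the critical dimension $d=4$, Chen, Holmer and Shen \cite{CHS} recently showed that there are no other weak solutions. For $d\ge5$ the equation is energy supercritical, and the approximations are only known to converge weakly. To our knowledge it has remained open whether equality in \eqref{ei} can always be achieved. Struwe \cite{Str} proved that a sufficiently regular solution is unique among weak solutions satisfying \eqref{ei}; see also \cite{MM}. A loss of energy therefore requires a singularity.

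Singularities are now known to occur. Tao \cite{Tao} found them for defocusing systems, and Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for scalar equations, including \eqref{nls} with $d=8,9$. Self-similar blow-up for other powers was obtained in \cite{BCGS,OAI}. These examples do not decide the question, because the energy in the collapsing core tends to zero. Transfer of energy to high frequencies is also known, from the work of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} on $\mathbb T^2$ and the infinite cascades of \cite{Chen}. There the solutions are global and conserve energy. We show that the answer to the question is negative.

\begin{theorem}\label{T:main}
Let $d\ge7$ and $0<\varepsilon<1$. There exist $T>0$ and a weak solution $u$ of \eqref{nls} on $[0,T]$ with the following properties.
\begin{itemize}
\item[(i)] $u$ is smooth on $[0,T)\times\R^d$, and $u$, $\nabla u$ are bounded on $[0,T']\times\R^d$ for each $T'<T$.
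\item[(ii)] $E(u(t))=1$ for $0\le t<T$, while $E(u(T))<\varepsilon$.
\item[(iii)] As $t\uparrow T$, the densities $\mathcal E(u(t))$ converge weakly as measures to $\mathcal E(u(T))+(1-E(u(T)))\,\mathfrak m$, where $\mathfrak m$ is the uniform probability measure on a cube of dimension $d-5$.
\item[(iv)] Every weak solution on $[0,T]$ with datum $u(0)$ that satisfies \eqref{ei} coincides with $u$.
\end{itemize}
In particular, no weak solution with datum $u(0)$ conserves energy on $[0,T]$.
\end{theorem}

Let us comment on the statement. The equation has no force and no potential. By (iv), the loss cannot be avoided by a better choice of weak solution. The datum is smooth, but it contains distant wave packets of unbounded frequency, and we do not claim that it lies in $H^s$ for any $s>1$. The dimensions $d=5,6$ are not covered; see Section \ref{S:ext}.

The mechanism is the following. The energy is carried by plane waves in two variables, confined in five other variables by a shrinking trap. At each stage a resonant interaction multiplies their frequency by about $\sqrt2$. It uses rectangles with one vertex near the origin, as in \cite{CKSTT}. The trap and the interaction are driven by waves of much lower frequency, which have almost no energy. These driving waves need a force, and we replace the force by collisions with fast packets that come in from far away. Imitating a force by oscillations goes back to Shnirelman \cite{Shn}; for the Schr\"odinger equation see Christ \cite{Chr} and Sarychev \cite{Sar}. We describe collisions by multiphase geometric optics in a Wiener algebra, as in \cite{CDS}. The remaining error is removed by solving backwards from the singular time, as in Merle \cite{Mer}.

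\section{Proof of Theorem \ref{T:main}}

We write $z=(x,y)\in\R^{d-5}\times\R^5$ and identify the plane of the first two coordinates of $x$ with $\mathbb C$. Let $Q=(-1,1)^{d-5}$. The word Gevrey always refers to the class of order $2$.

The construction runs through stages $k\ge k_0$. Stage $k$ uses the parameters
\begin{gather*}
\delta=k^{-3},\quad R=4k,\quad M=k^{10},\quad \kappa=M^6,\\
\tau=k^{-n_*},\quad \zeta=\tau^{5/4},\quad N=\tau^{-10}=\zeta^{-8},\quad j=\lceil e^{\sqrt k}\rceil ,
\end{gather*}
to which we add the subscript $k$ when needed. We write $X\lesssim Y$ if $X\le k^CY$ for all large $k$, with an exponent $C$ depending only on $d$. We fix $n_*$ large compared with all these exponents, and then $k_0$ large depending on $n_*$ and $\varepsilon$. Multiplicative constants, including those in $O(\cdot)$ and $\asymp$, may depend on $n_*$ but not on $k$ or $k_0$.

The \emph{error} of a function $U$ is $iU_t+\Delta U-f(U)$. A function $F$ attached to stage $k$ is \emph{negligible} if
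$$
\|\langle y\rangle^rF\|_{H^r(\R^d)}\le C_re^{-M/4}\quad\text{for every } r,
$$
in the original variables and uniformly in time.

\subsection{Frequencies}
Put $\xi_{k_0}=2^{k_0/2}$ and
$$
\omega=\xi_k/(j+1+ij),\qquad \xi_{k+1}=(2j+1)\omega .
$$
Then $|\xi_{k+1}|^2=2|\xi_k|^2(1+O(j^{-2}))$. In stage $k$ the frequencies in $x$ are $\omega m$ with $m\in\Z[i]$. A \emph{state} is a finite family of functions $b=(b_m)_{m\in\Z[i]}$. The resonant part of the nonlinearity is
$$
\res_m(b)=\sum b_{m_1}\bar b_{m_2}b_{m_3},
$$
summed over $m_1-m_2+m_3=m$ with $(m_1-m_2)\perp(m_3-m_2)$.

Consider the sixteen points $m_{r,l}=(j+1)i^r+ji^l$, where $r,l\in\Z/4$. They are distinct already for $j=1$. Fix $m_*\in\Z[i]$ which, for $j=1$, differs from them and forms no right triangle with any two of them. This excludes only finitely many lines and circles. The conditions are polynomial in $j$, so they also hold for all large $j$.

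Let $\bb(A,B,Z,W)$ be the state with coefficients $i^rB$, $i^rA$, $i^rZ$ at $m_{r,r}$, $m_{r,r+1}$, $m_{r,r+2}$, and $W$ at $m_*$. Thus $A$ sits at the frequencies $i^r\xi_k$, and $B$ at $i^r\xi_{k+1}$, while $Z$ and $W$ sit at frequencies $O(|\xi_k|/j)$.

\begin{lemma}\label{L:res}
We have $\res(\bb(A,B,Z,W))=\bb(A',B',Z',W')$ for some $Z',W'$, where
$$
A'=(V-3|A|^2)A+4ZB\bar A,\qquad B'=(V-3|B|^2)B+2\bar ZA^2,
$$
and $V=2|W|^2+8(|A|^2+|B|^2+|Z|^2)$.
\end{lemma}

\begin{proof}
For three of the sixteen points, $(m_1-m_2)\cdot(m_3-m_2)$ is a quadratic form in $(j+1,j)$ with bounded integer coefficients. As $j$ is large, it vanishes only if all its coefficients do. It follows that the fourth vertex of the rectangle is again one of the sixteen points. Moreover, two pairs of points are the diagonals of a rectangle exactly when they have the same sums of $i^r$, of $i^l$, and of $\operatorname{Re}i^{l-r}$.

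Write the coefficient at $m_{r,l}$ as $i^rc_{l-r}$, with $(c_0,c_1,c_2,c_3)=(B,A,Z,0)$. By rotation it suffices to take $m=m_{0,l}$. Degenerate rectangles contribute $(V-|c_l|^2)c_l$. A sum of two powers of $i$ determines the summands unless it is zero. Hence, with $r=\pm1$ and $l'=l-(-1)^lr$, the remaining triples $(m_2;m_1,m_3)$ are, up to the order of $m_1,m_3$,
\begin{itemize}
\item[(a)] $(m_{r,l'};\,m_{0,l'},m_{r,l})$;
\item[(b)] $(m_{2,l'};\,m_{r,l},m_{-r,l'})$ and $(m_{2,l};\,m_{1,l},m_{-1,l})$;
\item[(c)] $(m_{r,l+2};\,m_{0,l'},m_{r,l'+2})$ and $(m_{0,l+2};\,m_{0,l+1},m_{0,l-1})$;
\item[(d)] $(-m;\,m',-m')$ with $|m'|=|m|$, $m'\ne\pm m$.
\end{itemize}
Type (a) gives $2(c_1^2+c_3^2)\bar c_{l+2}$ for even $l$, and $4c_0c_2\bar c_l$ for odd $l$. The first triples of (b) and (c) give $-2c_{l-r}c_{l'+r}\bar c_{l'+2}$ and $2c_{l'}c_{l'+r}\bar c_{l+r}$, which cancel after summing over $r$. The second triples give $\mp2c_{l-1}c_{l+1}\bar c_{l+2}$. In (d), the pair $\pm im$ gives $-2|c_l|^2c_l$, and the two pairs in any other rotation orbit cancel. For $l=3$ the total is zero.
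\end{proof}

\subsection{A model for one stage}
We first regard $Z$ and $W$ as controls and use them to convert $A$ into $B$. If $V=\varpi(t)|y|^2+3|A|^2+3|B|^2$, the resonant equations for $A(t,y)$ and $B(t,y)$ are
\begin{equation}\label{model}
\begin{aligned}
iA_t+\Delta_yA&=(\varpi|y|^2+3|B|^2)A+4ZB\bar A,\\
iB_t+\Delta_yB&=(\varpi|y|^2+3|A|^2)B+2\bar ZA^2 .
\end{aligned}
\end{equation}
Let $G=\pi^{-5/4}e^{-|y|^2/2}$. It spans the kernel of $H=-\Delta_y+|y|^2-5$.

\begin{lemma}\label{L:model}
There are $T_k\asymp k^4$, a real function $\varpi$ on $[0,T_k]$, and functions $A,B,Z$ on $[0,T_k]\times\R^5$ that solve \eqref{model} up to $O(\tau^2)$ in every $C^r$ norm. All time derivatives of $\varpi$ are $O(1)$, and those of $A,B,Z$ are $O(1)$ in the Schwartz class. Moreover,
\begin{gather*}
A(0)=\delta_k^{1/2}G,\qquad B(0)=0,\qquad A(T_k)=0,\\
B(T_k)=e^{i\theta}\delta_{k+1}^{1/2}L_k^{-1}G(y/L_k),\qquad
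L_k^3=\frac{\delta_k}{2\delta_{k+1}}(1+O(k^{-2}))
\end{gather*}
for some $\theta\in\R$, and $\|A\|_2^2+2\|B\|_2^2=\delta_k(1+O(k^{-2}))$ throughout.
\end{lemma}

\begin{proof}
We use a slow time $\sigma\in[-k,k]$ and denote $\p_\sigma$ by a prime. Fix a smooth $r_1(\sigma)\le0$ equal to $0$ for $\sigma\le0$ and to $-1$ for $\sigma\ge1$. Let $\alpha_1$ be $\exp\int_0^\sigma r_1$, smoothly cut off to zero between $k-2$ and $k-1$. Put $r_2(\sigma)=-r_1(-\sigma)$ and $\alpha_2(\sigma)=(\delta_{k+1}/\delta_k)^{1/2}\alpha_1(-\sigma)$. Then $\alpha_p'=r_p\alpha_p+O(e^{-k})$ and $\alpha_1^2+2\alpha_2^2\ge1$.

We seek real functions $\varrho,\gamma,\vartheta_1,\vartheta_2$ of $\sigma$ and complex functions $P_1,P_2$ of $(\sigma,y/L)$. Define $L$, $t$, $\theta_p$ by
$$
L'=\varrho L,\qquad t'=L^2/\delta,\qquad \theta_p'=5/\delta+\vartheta_p,
$$
with $L=1$ and $t=\theta_p=0$ at $\sigma=-k$. Set $\varpi=L^{-4}-L_{tt}/(4L)$ and
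$$
(A,B,Z)=\frac{\sqrt\delta}{L}e^{\frac{iL_t|y|^2}{4L}}
\big(\alpha_1e^{-i\theta_1}P_1,\ \alpha_2e^{-i\theta_2}P_2,\ -i\gamma\alpha_2e^{i(\theta_2-2\theta_1)}G(y/L)\big).
$$
Under this lens transform, \eqref{model} holds up to $O(e^{-k})$ provided
\begin{align*}
HP_1&=\delta\big(iP_1'+(\vartheta_1+ir_1+\tfrac32i\varrho)P_1-3\alpha_2^2|P_2|^2P_1+4i\gamma\alpha_2^2GP_2\bar P_1\big),\\
HP_2&=\delta\big(iP_2'+(\vartheta_2+ir_2+\tfrac32i\varrho)P_2-3\alpha_1^2|P_1|^2P_2-2i\gamma\alpha_1^2GP_1^2\big).
\end{align*}
Expand the unknowns in powers of $\delta$, with $P_p=G+O(\delta)$ and $P_p-G\perp G$. At each order the right sides must be orthogonal to $G$. The real parts of these two conditions determine the next coefficients of $\vartheta_1,\vartheta_2$. The imaginary parts are a linear system for the next coefficients of $(\varrho,\gamma)$, with matrix
$$
\begin{pmatrix}3/2&4\alpha_2^2\int G^4\\ 3/2&-2\alpha_1^2\int G^4\end{pmatrix}.
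$$
Its determinant is bounded away from zero. We then invert $H$ on the Schwartz functions orthogonal to $G$. All coefficients and their derivatives are bounded uniformly in $k$, and we stop at order $n_*$.

Near $\sigma=-k$ we have $\alpha_2=r_1=0$, so the first equation gives $P_1=G$ and $\varrho=0$ at every order. Similarly $P_2=G$ and $\varrho=0$ near $\sigma=k$. The leading order of the linear system gives
$$
\big(\log(L^3(\alpha_1^2+2\alpha_2^2))\big)'=O(\delta).
$$
Hence $L^3(\alpha_1^2+2\alpha_2^2)=1+O(k^{-2})$, and the remaining assertions follow.
\end{proof}

Put $\ell_{k_0}=(2^{k_0}\delta_{k_0})^{-1/3}$, $t_{k_0}=0$, and
$$
\ell_{k+1}=L_k\ell_k,\qquad t_{k+1}=t_k+\ell_k^2T_k,\qquad T=\lim t_k\le 1 .
$$
Then $|\xi_k|\asymp2^{k/2}$, $\ell_k\asymp k2^{-k/3}$, and $\ell_k^3|\xi_k|^2\delta_k$ converges to a limit $c_*\ge1/2$. In stage $k$ we write $u=\ell^{-1}v(\ell^{-2}(t-t_k),x,y/\ell)$. The equation and the energy become
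\begin{gather}
iv_t+\Delta_yv+\ell^2\Delta_xv=f(v),\label{scaled}\\
E(u)=\tfrac12\ell^3\|\nabla_xv\|_2^2+\tfrac12\ell\|\nabla_yv\|_2^2+\tfrac14\ell\|v\|_4^4 .\label{energy}
\end{gather}
The two facts about these scales that we need are
\begin{equation}\label{scales}
\Omega:=\ell^2|\omega|^2=2^{k/3+o(k)},\qquad \ell^2|\xi_k|=2^{-k/6+o(k)} .
\end{equation}
At time $t$, a state $b$ represents the function $\sum b_m(z)e^{i(\omega m\cdot x-\Omega|m|^2t)}$.

\subsection{Profiles}\label{S:prof}
Near a time $t_*$ we use the fast time $s=N(t-t_*)$, $|s|\le\kappa$. Put $(c_1,D_1)=(\kappa,M^{40})$, $(c_2,D_2)=(1,\zeta^{-1})$, and
$$
\psi_p=\frac{c_p(y_p+D_p)^2}{4(c_ps+D_p)},\qquad \upsilon_p=2\p_p\psi_p,\qquad p=1,2,
$$
where $\p_p=\p_{y_p}$. These phases satisfy $\p_s\psi_p+(\p_p\psi_p)^2=0$, and their velocities $\upsilon_p$ are close to $c_p$. Their slight curvature will make the fast packets disperse quickly.

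A \emph{profile} is a finite family $a=(a_\nu(s,z))$ with labels $\nu=(m,q,n)\in\Z[i]\times\Z\times\Z^2$, subject to $|\nu|:=|m|/j+|n_1|+|n_2|\le M$. It represents
$$
v=\sum a_\nu\exp i(\omega m\cdot x-\Omega qt+Nn_1\psi_1+Nn_2\psi_2).
$$
A label is \emph{free} if $q=|m|^2$ and $n\in\{0,1\}^2$, and \emph{bound} otherwise. We regard a state as a profile with free labels and $n=0$. Conversely, at a fixed time the components with $n=0$ represent the same function as a state, which we denote by $\st a(s)$.

Let $\mathbf c_n=(n_1\kappa,n_2,0,0,0)$ and $\mathcal T_n=\p_s+\mathbf c_n\cdot\nabla_y$. Apart from the terms with $|\nu|>M$, equation \eqref{scaled} follows from
\begin{equation}\label{prof}
\mathcal T_na_\nu-iN^{-1}\mathcal D_\nu a_\nu=\mathcal R_\nu(a),
\end{equation}
where
\begin{align*}
\mathcal R_\nu(a)&=(\mathcal C_1+\mathcal C_2)a_\nu+iN^{-1}(\mathcal L_ma_\nu-f_\nu(a)),\\
f_\nu(a)&=\textstyle\sum_{\nu_1-\nu_2+\nu_3=\nu}a_{\nu_1}\bar a_{\nu_2}a_{\nu_3},\\
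\mathcal C_p&=-n_p\big((\upsilon_p-c_p)\p_p+\tfrac12(\p_p\upsilon_p)\big),\\
\mathcal L_m&=\Delta_y+\ell^2\Delta_x+2i\ell^2\omega m\cdot\nabla_x,\\
\mathcal D_\nu&=\Omega(q-|m|^2)-\tfrac14N^2\textstyle\sum_p(n_p^2-n_p)\upsilon_p^2 .
\end{align*}

Let $\mathcal F$ be the Fourier transform in $x$, normalized so that
$$
|F|_0=\int\sup_{s,y}|\mathcal FF(s,\eta,y)|\,d\eta
$$
is an algebra norm dominating the supremum. Give the variables $(s,x,y)$ the weights $\rho=(M^{-9},(jM)^{-1},M^{-1})$ and define
$$
\|a\|=\sum_\nu e^{|\nu|}\sum_\alpha\frac{\lambda^{|\alpha|}\rho^\alpha}{\alpha!\,|\alpha|!}\,|\p_{s,z}^\alpha a_\nu|_0 .
$$
This is again an algebra norm. Let $[a]$ be the same sum with $|\p^\alpha a_\nu|_0$ replaced by $j^{-1}|m|\sup|\p^\alpha a_\nu|$, the supremum being restricted to $x\in Q$. This seminorm measures the part of $a$ that carries energy. It satisfies
$$
[a]\le M\|a\|,\qquad [a\tilde a]\le[a]\|\tilde a\|+\|a\|[\tilde a].
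$$

We start with $\lambda=1$ and lower $\lambda$ by $c/M$ at each operation, with $c$ small. Each time step will use $O(M)$ operations, so $\lambda$ stays above $1/2$, and we omit it from the notation. The following bounds hold for both $\|\cdot\|$ and $[\cdot]$, on profiles supported in $|y|\le2\kappa^2$.
\begin{itemize}
\item A derivative in $s$, $x$, $y$ has norm $O(M^{11})$, $O(jM^3)$, $O(M^3)$ respectively, since $\sup_r(r+1)^2(1-c/M)^r=O(M^2)$.
\item The shears $y\mapsto y\pm s\mathbf c_n$ with $n\in\{0,1\}^2$, and $y_2\mapsto y_2+\epsilon y_1$ with $|\epsilon|\le2/\kappa$, have norm at most $1$. Indeed, they increase the terms of order $r$ by at most $(1+CM^{-2})^r$. Hence integrating $\mathcal T_n$ has norm $O(\kappa)$ for free labels.
\item On free labels $\mathcal C_1$ has norm $O(M^{-19})$. The norm of $\mathcal C_2$ is $\lesssim\zeta$, and that of $\mathcal L_m$ is $\lesssim1$ by \eqref{scales}.
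\item On bound labels $\mathcal D_\nu^{-1}$ has norm $O(N^{-2})$, by a Neumann series. If $q\ne|m|^2$, the first term of $\mathcal D_\nu$ dominates by \eqref{scales}. Otherwise we use $n_p^2-n_p\ge0$ and $\upsilon_p=c_p(1+O(M^{-1}))$.
\end{itemize}
We solve \eqref{prof} approximately by the iteration $a\mapsto\hat a$ given by
\begin{equation}\label{iter}
\begin{aligned}
\hat a_\nu&=iN\mathcal D_\nu^{-1}(\mathcal R_\nu(a)-\mathcal T_na_\nu)&&\text{for bound }\nu,\\
\mathcal T_n\hat a_\nu&=\mathcal R_\nu(a)&&\text{for free }\nu.
\end{aligned}
\end{equation}
Suppose that the iterates have norms at most $N^C$ and that successive differences decrease by a factor $1/M$. Then the $M$th iterate has negligible error. Indeed, its defect in \eqref{prof} is controlled by the last difference. The discarded labels gain $e^{-M}$ from the weight $e^{|\nu|}$. Returning to the original variables and taking $r$ derivatives costs only $2^{C_rk}$.

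\subsection{Checkpoints}\label{S:check}
Take $A,B,Z$ from Lemma \ref{L:model} and multiply them by $e^{-ik^3t}$. Define $W>0$ on $|y|\le2k$ by
$$
2W^2=k^3+\varpi|y|^2-5|A|^2-5|B|^2-8|Z|^2 .
$$
Multiply all four functions by a cutoff equal to $1$ for $|y|\le k$ and supported in $|y|\le2k$. Then convolve them in $y$, at scale $1/k$, with a compactly supported Gevrey kernel of integral one with sufficiently many vanishing moments. Let $\chi_k(x)$ be the indicator function of $(1+1/j)Q$, mollified at scale $1/j$ by a product of nonnegative Gevrey bumps. Then $\chi_k=1$ on $Q$, the set $\supp\chi_k\setminus Q$ has measure $O(1/j)$, and $\|\chi_k\|\le(C\log j)^{d-5}\lesssim1$.

Choose times $0=\sigma_0<\dots<\sigma_J=T_k$, with $\sigma_1=\tau^2$ and all other steps between $\tau/2$ and $\tau$. Thus $J\lesssim1/\tau$. The \emph{checkpoints} are the states
$$
b^0=\chi_k\bb(A(0),0,0,0),\qquad b^h=\chi_k\bb(A,B,Z,W)(\sigma_h)\quad(0<h<J),
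$$
and $b^J$, which is the state $b^0$ of stage $k+1$ written in the variables of stage $k$. They are supported in $\supp\chi_k\times\{|y|\le R\}$ and satisfy
$$
\|b^h\|\lesssim1,\qquad \textstyle\sum_m|b^h_m|=O(k^{3/2}).
$$
After multiplying the checkpoints, in chronological order, by constants of modulus one, we have
\begin{equation}\label{step}
\big[e^{4i\zeta}b^{h+1}-b^h-i(\sigma_{h+1}-\sigma_h)(\Delta_yb^h-\res(b^h))\big]\lesssim\tau^2 .
\end{equation}
To see this, note that the components $Z,W$ have weight $O(1/j)$ and can be ignored. For $A,B$, Lemmas \ref{L:res} and \ref{L:model} and Taylor's formula give the bound for derivatives of order at most $n_*$. When $h=0$ we simply use $\sigma_1=\tau^2$. All functions involved satisfy $|\p_y^\alpha F|\lesssim k^{2|\alpha|}|\alpha|!^2$, so the higher derivatives contribute $\lesssim(5k^2/M)^{n_*}\le\tau^2$. These estimates hold in every orthonormal frame for $y$.

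We reserve the last $2\kappa/N$ units of each step $[\sigma_h,\sigma_{h+1}]$ for a collision. On the rest of the step we apply \eqref{iter} with $n=0$ only and with $N$ replaced by $1/\tau$. We start from $b^h$ and choose the initial values of the free components so that the initial state is $b^h$. The iteration preserves supports and has Lipschitz constant $\lesssim\tau$. By \eqref{scales}, the first iterate equals $b^h+i(t-\sigma_h)(\Delta_yb^h-\res(b^h))$ up to $O(2^{-k/7})$. We obtain a profile with negligible error and $\|a-b^h\|\lesssim\tau$. Its final state $b^-$ and the next checkpoint $b^+=b^{h+1}$ satisfy
\begin{equation}\label{pm}
\|b^\pm\|\lesssim1,\qquad [b^+-e^{-4i\zeta}b^-]\lesssim\tau^2 .
\end{equation}

\subsection{Collisions}
We now pass from $b^-$ to $b^+$ by means of three fast waves. Two of them form a grating, which scatters the third into the slow wave. Call a component \emph{odd} or \emph{even} according to the parity of $n_1$.

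\begin{lemma}\label{L:coll}
There is a profile $a$ on $|s|\le\kappa$, with negligible error and supported in $\{x\in\overline{3Q},\ |y|\le2\kappa^2\}$, such that:
\begin{itemize}
\item[(a)] $\st a(-\kappa)=b^-$, and $\st a(\kappa)-b^+$ is negligible;
\item[(b)] at $s=\pm\kappa$ only components with $n\in\{0,1\}^2$ are present, and they are supported in $|y-s\mathbf c_n|_\infty\le3R$;
\item[(c)] components with $m\ne0$ vanish for $x\notin\supp\chi_k$;
\item[(d)] $\|a_{\rm even}\|\lesssim\zeta^{-1}$, $\|a_{\rm odd}\|\lesssim(N\zeta)^{1/2}$, and $[a-b^-]\lesssim\tau^{3/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $D=D_1$. Take a real Gevrey bump $\phi$ supported in $[-1,1]$, normalized by $\int\phi(r)^2D(D+r)^{-1}dr=1$, and put
$$
\mu(s,y_1)=\Big(\frac{\kappa D}{\kappa s+D}\Big)^{1/2}\phi\Big(\frac{D(y_1-\kappa s)}{\kappa s+D}\Big).
$$
It solves $\mathcal T_n\mu=\mathcal C_1\mu$ when $n_1=1$. Let $\Theta(x,y_2,\dots,y_5)$ be a Gevrey cutoff equal to $1$ for $x\in2Q$, $|y_p|\le2R$, and supported where $x\in\overline{3Q}$, $|y_p|\le3R$. Let $\mathbf e$ be the unit vector in the direction $y_2$. For a state $S$, let $a^0(S)$ be the profile with the free components
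\begin{align*}
n=(0,0)&:\ b^-(z),& n=(1,0)&:\ \sqrt{N\zeta}\,\mu\,\Theta(z),\\
n=(0,1)&:\ S(z-s\mathbf e),& n=(1,1)&:\ \sqrt{N\zeta}\,\mu\,\Theta(z-s\mathbf e),
\end{align*}
where the two odd components have $m=q=0$.

We iterate on pairs $(S,a')$, starting from $(0,0)$. Given $a=a^0(S)+a'$, define $\hat a=a^0(S)+\hat a'$ by \eqref{iter}. At $s=-\kappa$ the free components of $\hat a'$ with $n\neq0$ vanish, and those with $n=0$ are chosen so that $\st\hat a(-\kappa)=b^-$. Then put
\begin{equation}\label{update}
\hat S=S+\frac{i}{2\zeta}\big(b^+-\st\hat a(\kappa)\big).
\end{equation}

\emph{Supports.} After $l$ iterations, the support of $a_\nu$ satisfies
\begin{gather*}
|y_1|\le R\ \text{ if }n_1\ne1,\qquad |y_1-\kappa s|\le2\ \text{ if }n_1\ne0,\\
|y_2|\le R'\ \text{ if }n_2\ne1,\qquad |y_2-s|\le R'\ \text{ if }n_2\ne0,
\end{gather*}
and $|y_3|,|y_4|,|y_5|\le R'$. Here $R'=3R$ for odd components and $R'=R+2lR/\kappa\le R+1$ for even ones. Indeed, if a product has $n_p\ne1$, or $n_p\ne0$, then so does one of its factors. An even product with odd factors also has an even factor, so it is supported in $|s|\le2R/\kappa$. This accounts for the growth of $R'$. Integration of $\mathcal T_n$ and the update \eqref{update} preserve the constraints. In the same way, even components and components with $m\ne0$ vanish for $x\notin\supp\chi_k$. This proves (b) and (c). It also shows that both cutoffs $\Theta$ equal $1$ wherever $\mu$ meets an even component.

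\emph{Contraction.} Let $\|a\|_*=\zeta\|a_{\rm even}\|+(N\zeta)^{-1/2}\|a_{\rm odd}\|$. We work where
\begin{equation}\label{pairnorm}
\zeta\|S\|+\zeta^{-1/2}\|a'\|_*\lesssim1 .
\end{equation}
There $N^{-1}f$ has Lipschitz constant $\lesssim\zeta+N^{-1}\zeta^{-2}\lesssim\zeta$ in $\|\cdot\|_*$. The first term comes from products with at least two odd factors, and the second from the others. Since $\mathcal T_na^0=\mathcal C_1a^0$, the map $(\zeta S,a')\mapsto\hat a'$ has size $\lesssim\zeta$ at the origin. Its Lipschitz constant is $\lesssim\zeta$ in $\zeta S$ and at most $M^{-2}$ in $a'$.

The terms of $N^{-1}f(a^0)$ with $n=0$ and two odd factors add up to
$$
\zeta\mu^2\big(4b^-+2S(z-s\mathbf e)\big).
$$
The substitution $r=D(y_1-\kappa s)/(\kappa s+D)$ shows that, for $|y_1|\le R$, we have $\int\mu^2ds=1$ and
$$
\mathcal KS:=\int\mu^2S(z-s\mathbf e)\,ds=\int\frac{D\phi(r)^2}{D+r}\,S\Big(z-\frac{D(y_1-r)}{\kappa(D+r)}\mathbf e\Big)dr .
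$$
Thus $I-\mathcal K$ has norm $O(RM^3/\kappa)\le M^{-2}$, and \eqref{update} reads
\begin{equation}\label{newS}
\hat S=(I-\mathcal K)S+\frac i{2\zeta}\big(b^+-(1-4i\zeta)b^--Y\big).
\end{equation}
The remainder $Y$ has two parts. The first consists of the cubic terms with two odd factors in which some factor comes from $a'$. The second collects the products of three even factors, the terms with $\mathcal L_m$, and the bound components. Its size and Lipschitz constant are $\lesssim N^{-1}\zeta^{-3}$. Hence the Lipschitz constant of $Y$ is $\lesssim\zeta^{1/2}$ in $\zeta S$ and $\lesssim1$ in $a'$.

It follows that the iteration contracts by a factor $1/M$ in the norm on the left of \eqref{pairnorm}. The first iterate satisfies \eqref{pairnorm} by \eqref{pm}, hence so do all $M$ iterates, uniformly. By Section \ref{S:prof} the last one has negligible error, and \eqref{update} gives (a). The first two bounds in (d) follow from \eqref{pairnorm}.

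\emph{The seminorm.} Let $X_1=(N\zeta)^{-1/2}[a'_{\rm odd}]$, $X_2=[a'_{\rm even}]$ and $X_3=[S]$. We have $[a^0_{\rm odd}]=0$, and the bounds above give $\|a'\|_*\lesssim\zeta$. The product rule for $[\cdot]$, together with \eqref{pm} and \eqref{newS}, yields
\begin{align*}
\hat X_1&\le X_1/M+k^CN^{-1}\zeta^{-2},\\
\hat X_2&\le X_2/M+k^C(\zeta+\zeta X_3+X_1),\\
\hat X_3&\le X_3/M+k^C(\zeta^{-1}\tau^2+\zeta+X_2+\zeta^{-1}X_1).
\end{align*}
Therefore $X_1\lesssim\zeta^6$, $X_2\lesssim\zeta$ and $X_3\lesssim\tau^{3/4}$ for all iterates. This completes (d).
\end{proof}

The function represented by $a-b^-$, or by any group of its components, satisfies
\begin{equation}\label{cheap}
E+\|\cdot\|_{L^2}^2\lesssim\tau^{3/2}
\end{equation}
in the original variables. Indeed, all terms of \eqref{energy} are exponentially small in $k$, except those in which $\nabla_x$ falls on $e^{i\omega m\cdot x}$. Since $\ell^3|\xi_k|^2\lesssim1$, these contribute $\lesssim[a-b^-]^2$ over $Q$. By (c) they contribute $\lesssim N/j$ outside $Q$.

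\subsection{Free flight}
Fix $n\in\{0,1\}^2\setminus\{0\}$, and let $v_0$ be the part of the collision with this $n$ at $s=\kappa$ or at $s=-\kappa$. Put $\mathfrak a=(N\zeta)^{1/2}$ if $n_1=1$, and $\mathfrak a=\zeta^{-1}$ otherwise. Shift time so that $s=Nt$.

To each $p=1,\dots,5$ we attach three operators $\Gamma_p$ and two functions of $t$. If $p\le2$ and $n_p=1$, let $\theta_p=D_p/(c_pN)$ and
\begin{gather*}
\Gamma_p\in\{1,\ iN^{-1}\p_p,\ \theta_p^{-1}(y_p+D_p+2i(t+\theta_p)\p_p)\},\\
g_p=\min(N,\theta_p/|t+\theta_p|),\qquad h_p=1+|t|/\theta_p .
\end{gather*}
For the other $p$ let
$$
\Gamma_p\in\{1,\ i\p_p,\ y_p+2it\p_p\},\qquad g_p=\min(1,1/|t|),\qquad h_p=1+|t| .
$$
Put $g=g_1\cdots g_5$. Then $\int g\,dt=O(\theta_1\log N)$ if $n_1=1$, and $\int g\,dt=O(\theta_2\log N)$ otherwise. For $n=(1,1)$, use that $g_1\le4\theta_1/\theta_2$ where $|t+\theta_2|\le\theta_2/2$, and $g_2\le2$ elsewhere. In all cases
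\begin{equation}\label{g}
\mathfrak a^2\int_\R g\,dt\lesssim\zeta,\qquad g\le N^2,\qquad g\le C|t|^{-5}\ \text{ for }|t|\ge1 .
\end{equation}

\begin{lemma}\label{L:flight}
Equation \eqref{scaled} has a global solution $v$ through $v_0$. For all $t$, $\alpha$, $\beta$, $p$ and $l$,
\begin{gather}
\|\p_y^\alpha\p_x^\beta v\|_2+g^{-1/2}\|\p_y^\alpha\p_x^\beta v\|_\infty
\lesssim\mathfrak a\,N^{2|\alpha|}(N|\xi_k|)^{|\beta|}(|\alpha|+|\beta|)!^2,\label{fl1}\\
\|(y-s\mathbf c_n)_p^{\,l}\,v\|_2\lesssim\mathfrak a\,(CMh_p)^l\,l!^2 .\label{fl2}
\end{gather}
\end{lemma}

\begin{proof}
The operators $\Gamma_p$ commute with the linear equation, and
\begin{equation}\label{leib}
\Gamma(v_1\bar v_2v_3)=(\Gamma v_1)\bar v_2v_3-v_1\overline{\Gamma v_2}\,v_3+v_1\bar v_2\Gamma v_3 .
\end{equation}
Apply the one-dimensional inequality $\|F\|_\infty^2\le\|F\|_2\|F'\|_2$ to $F$, and to $F$ times a quadratic phase. This gives
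$$
\sup_{y_p}|F|^2\le Cg_p\sum_{\Gamma_p}\int|\Gamma_pF|^2dy_p .
$$
Let $\|v\|_t$ be the sum of the norms of $\mathcal F(\Gamma_1\cdots\Gamma_5v)$ in $(L^1\cap L^2)_\eta L^2_y$, over all choices of the $\Gamma_p$. The linear flow preserves this norm. In each term produced by \eqref{leib}, and in each variable $y_p$, two of the three factors carry no operator. We take their supremum in that variable and use Young's inequality in $\eta$. Thus
\begin{equation}\label{tri}
\|v_1\bar v_2v_3\|_t\le Cg(t)\prod\|v_l\|_t,\qquad \|v\|_\infty^2\le Cg(t)\|v\|_t^2 .
\end{equation}
When $n_p=1$, the third operator $\Gamma_p$ annihilates $e^{iN\psi_p}$. So Lemma \ref{L:coll} gives $\|v_0\|_t\lesssim\mathfrak a$ at the initial time. By \eqref{g}, the Picard iteration for Duhamel's formula converges on all of $\R$, and $\|v\|_t\lesssim\mathfrak a$.

Fix $t_0=s_0/N$ and $p$, and put $\Gamma_*=(y-s_0\mathbf c_n)_p+2i(t-t_0)\p_p$. By Leibniz' rule, the first estimate in \eqref{tri} holds with the same constant for the two norms
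$$
\sum_{\alpha,\beta}\frac{\|\p_y^\alpha\p_x^\beta v\|_t}{N^{2|\alpha|}(N|\xi_k|)^{|\beta|}\alpha!\beta!(|\alpha|+|\beta|)!},
\qquad
\sum_l\frac{\|\Gamma_*^lv\|_t}{(CMh_p(t_0))^l\,l!^2}.
$$
Both are $\lesssim\mathfrak a$ for $v_0$. For the first, the weights dominate the frequencies of the phases. For the second, if $n_p=1$ then $\Gamma_*$ acts on the amplitude of $v_0$ as
$$
\frac{c_ps_0+D_p}{c_ps+D_p}(y_p-c_ps)+2i(t-t_0)\p_p,\qquad s=\pm\kappa,
$$
and otherwise as $y_p+2i(t-t_0)\p_p$. Apply it $l$ times, lowering $\lambda$ by $1/(8l)$ each time. By Lemma \ref{L:coll}(b), each application costs $O(Ml^2h_p(t_0))$. The Picard iteration therefore converges in both norms. The first gives \eqref{fl1}, and the second, at $t=t_0$, gives \eqref{fl2}.
\end{proof}

Let $\chi$ be a Gevrey cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The function
$$
\tilde v=v\prod_{p=1}^5\chi\Big(\frac{(y-s\mathbf c_n)_p}{M^5h_p}\Big)
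$$
is called a \emph{packet}. An incoming packet is used from the original time $0$ until $s=-\kappa$. An outgoing packet is used from $s=\kappa$ until the original time $T$. By \eqref{fl2} with $l=M$, the $L^2$ norm of $v$ on the set where the cutoff differs from $1$ is at most $e^{-M}$. Interpolation with \eqref{fl1} and \eqref{fl2} shows that $v-\tilde v$ and the error of $\tilde v$ are negligible. Since $v$ conserves mass and energy, \eqref{cheap} holds for the packet at all times.

The three packets present on either side of a collision have disjoint supports. On these supports, in the variables of their stage,
\begin{equation}\label{supp}
\tfrac12|s|\le|y|\le3\kappa|s|,\qquad |(y_3,y_4,y_5)|\le4M^5(1+|s|/N).
\end{equation}

The error of an outgoing packet must also decay rapidly as $t\to T$, so we modify the packet at late times. Suppose that it comes from stage $K$, and use the original variables. By \eqref{fl1}, $F_0=\tilde v(T)$ satisfies
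$$
\sum_\alpha\frac{2^{-CK|\alpha|}}{\alpha!\,|\alpha|!}\|\p^\alpha F_0\|_{H^d}\le2^{CK}.
$$
Define
$$
F_{l+1}(t)=F_0+i\int_T^t(\Delta F_l-f(F_l))\,dt' .
$$
Let $C_1$ be a large integer and $k\ge C_1K$. Perform $M_k$ iterations on $[t_k,T]$, shrinking the radius of the above algebra norm by a factor $1-1/(2M_k)$ each time. Successive differences decrease by a factor $2^{CK}M_k^4(T-t_k)\le1/e$, because $T-t_k\le2^{-k/2}$. On $[t_k,t_{k+1})$ we replace the packet by $F_{M_k}$.

The new function is supported in $\supp F_0$ and tends to $F_0$ in $H^d$ as $t\to T$. Its error and its jump at $t_{k+1}$ are negligible for stage $k$. Its difference from $\tilde v$ is negligible for stage $K$. This last fact follows from Gronwall's inequality in $L^2$ and interpolation, since both functions are bounded by $2^{CK}$ and agree at $T$. It controls the first jump and preserves \eqref{cheap}.

\subsection{The approximate solution}
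We use a different frame in $\R^5$ for each collision $e$. Let $N_e,\ell_e,\dots$ be the parameters of its stage, and let $t_e$ be its central time in the original variables. Since $\sum_eN_e^{-1/3}$ is small, we can choose angles $\phi_e$ such that the intervals $|\phi-\phi_e|\le N_e^{-1/3}$ are disjoint and lie in $(0,\pi/2)$. As the $(y_1,y_2)$-plane of $e$ we take
$$
\Pi_e=\{(w\cos\phi_e,\ w\sin\phi_e,\ 0):w\in\R^2\}.
$$
The \emph{core} is the function given alternately by the profiles of Section \ref{S:check} and of Lemma \ref{L:coll}. Let $U$ be the sum of the core and all the packets.

At each time the summands have disjoint supports. To check this, call $e$ active if $|t-t_e|\le N_e^{-1/2}\ell_e^2$. If $e$ is not active, \eqref{supp} places its packets within an angle $N_e^{-1/3}$ of $\Pi_e$, and these cones are disjoint. If $e$ is active, its packets and the core lie in $|y|\le3\kappa_eN_e^{1/2}\ell_e$. A packet of any other collision $e'$ then satisfies
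$$
|y|\ge\frac{N_{e'}|t-t_{e'}|}{2\ell_{e'}}\ge c\,\tau_e^2N_e\ell_e,
$$
which is much larger. Here we used that $|t_e-t_{e'}|\ge c\max(\tau_e^2\ell_e^2,\tau_{e'}^2\ell_{e'}^2)$, that $N_k/\ell_k$ increases with $k$, and that $\tau_k^2N_k\ell_k$ decreases. Finally, between the collisions of stage $k$ the core lies in $|y|\le4k\ell_k$. The packets lie in $|y|\ge c\kappa_k\ell_k$: for stages up to $k+1$ use $|s|\ge\kappa_{e'}$, and for later stages use $|t-t_{e'}|\ge\ell_k^2$.

Consequently the error of $U$ is the sum of the errors of its summands. On $[t_k,t_{k+1}]$ we measure it in the norms
$$
\|w\|_{r,k}^2=\sum_{|\alpha|+2|\beta|\le r}\|\Lambda_k^{r-|\alpha|-2|\beta|}\p_y^\alpha\p_x^\beta w\|_2^2,
\qquad \Lambda_k=(16^k+\ell_k^{-4}|y|^2)^{1/2}.
$$
Every error or jump on this interval is negligible for some stage $K\ge k/C_1$. There are polynomially many of them for each $K$, and only finitely many jumps in all. Hence
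\begin{equation}\label{err}
\int_{t_k}^{t_{k+1}}\|iU_t+\Delta U-f(U)\|_{r,k}\,dt+\sum\|\text{jumps of }U\|_{r,k}\le C_re^{-k^9}.
\end{equation}

We claim that on the same interval
\begin{equation}\label{mult}
|\p_y^\alpha\p_x^\beta U|\le C_{\alpha\beta}P(t)\Lambda_k^{|\alpha|+2|\beta|},\qquad \int_{t_k}^{t_{k+1}}P^2dt\le Ck^7 .
\end{equation}
As the supports are disjoint, we may treat the summands separately. For the core, and for packets of stages $K\le2k$, a derivative costs less than $4^k$. Between collisions the core is $O(k^{3/2}/\ell_k)$, for a time $O(k^4\ell_k^2)$, and contributes $O(k^7)$ to $\int P^2$. A collision or an unmodified packet of stage $K$ contributes at most $K^C\zeta_K$, by Lemma \ref{L:coll}(d), \eqref{g} and \eqref{fl1}. These contributions add up to at most $\sum_KK^C\tau_K^{1/4}\le1$. The modified packets are bounded by $2^{Ck/C_1}$ and contribute at most $1$.

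There remain the incoming packets of stages $K>2k$. For them $|t-t_e|\ge\ell_k^2$, so \eqref{g} and \eqref{fl1} give
\begin{equation}\label{far}
|\p_y^\alpha\p_x^\beta U|\le C_{\alpha\beta}2^{o(K)}\,\ell_K^4\ell_k^{-5}\,\ell_K^{-|\alpha|}|\xi_K|^{|\beta|}.
\end{equation}
Here $\ell_K^4\ell_k^{-5}\le2^{-K/2+o(K)}$ and $|\xi_K|\le\ell_K^{-2}$. By \eqref{supp}, $\Lambda_k\ge\ell_K^{-1}$ on their supports. This proves \eqref{mult}. It also shows that the sum defining $U$ is locally finite for $t<T$. By \eqref{far}, $U$ and $\nabla U$ are bounded on each stage.

\subsection{The exact solution}
We look for $u=U+w$, where $w$ has jumps opposite to those of $U$. For $r\ge4d$, Sobolev's inequality applied to the factor with fewer derivatives gives
$$
\|w_1w_2\|_{r,k}\le C_r\big(\|w_1\|_{r,k}\|w_2\|_{r-1,k}+\|w_1\|_{r-1,k}\|w_2\|_{r,k}\big).
$$
By \eqref{mult}, multiplication by $U$ has norm at most $C_rP$. Since $|\nabla\Lambda_k|\le\ell_k^{-2}$, the usual energy estimate shows that $e^{it\Delta}$ has norm at most $\exp(C_r\ell_k^{-2}|t|)$. Thus the equation for $w$ is locally well posed in these norms. As long as $\|w\|_{r-1,k}$ stays bounded, $\|w\|_{r,k}$ grows at a rate at most $C_r(\ell_k^{-2}+P^2)$, apart from the sources in \eqref{err}. The integral of this rate over stage $k$ is $O(k^7)$. Note also that $\|w\|_{r,k}\le\|w\|_{r,k+1}$.

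Solve backwards from $w(t_K)=0$. On each stage $k<K$, Gronwall's inequality gives
\begin{equation}\label{w}
\|w(t)\|_{r,k}\le C_r\sum_{k'\ge k}\exp(C_rk'^8-k'^9).
\end{equation}
For $r=4d$ and large $k_0$ the right side is less than $1$, so a continuity argument extends $w$ down to time $0$. The estimate for larger $r$ follows by induction. Let $K\to\infty$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally to a function $w$ on $[0,T)$ satisfying \eqref{w}. Then $u=U+w$ solves \eqref{nls} and has property (i).

By \eqref{cheap}, the masses and energies of all the packets add up to at most
\begin{equation}\label{total}
\sum_{k\ge k_0}k^C\tau_k^{1/2}<\varepsilon .
\end{equation}
In particular $u\in C([0,T);H^1\cap L^4)$. Denote mollification in $z$ by a subscript $\epsilon$, and put $\langle F_1,F_2\rangle=\operatorname{Re}\int F_1\bar F_2$. Then
$$
\frac d{dt}E(u_\epsilon)=\langle f(u_\epsilon)-f(u)_\epsilon,\p_tu_\epsilon\rangle .
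$$
On $[0,T']$ the first factor tends to zero boundedly in $H^1$, and the second is bounded in $H^{-1}$. So $E(u(t))$ is constant for $t<T$.

Let $u(T)$ be the sum of all outgoing packets at time $T$. By \eqref{total}, $E(u(T))<\varepsilon$. By \eqref{w} and \eqref{total}, the difference between $u(t)$ and the core converges to $u(T)$ strongly in $H^1\cap L^4$. The core differs from the function represented by the latest checkpoint by $o(1)$ in $H^1\cap L^4$, and it tends to zero in $L^2$. Its support shrinks to the subspace $y=0$.

By \eqref{energy}, only the $x$-derivatives of the modes $A$ and $B$ contribute to the limiting energy density of the checkpoints. Products of distinct modes tend to zero weakly, because $|\omega|\to\infty$ and $\chi_k^2\to1_Q$ in $L^1$. The diagonal terms, integrated in $y$, give
$$
2\ell_k^3\big(|\xi_k|^2\|A\|_2^2+|\xi_{k+1}|^2\|B\|_2^2\big)\chi_k(x)^2\longrightarrow2c_*1_Q(x)
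$$
by Lemma \ref{L:model}. Therefore $u$ is weakly continuous at $T$, and
$$
\mathcal E(u(t))\rightharpoonup\mathcal E(u(T))+2c_*\,1_Q(x)\,dx\otimes\delta_{y=0},
$$
with convergence of the total masses. Since $2c_*|Q|\ge1$, we have $E(u(T))<\varepsilon E(u(0))$. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda z)$ multiplies the energy by $\lambda^{4-d}$, so we may normalize $E(u(0))=1$. This proves (ii) and (iii).

\subsection{Uniqueness}
We use the relative energy argument of Struwe \cite{Str}, which for the cubic equation needs only the bounds in (i). Let $u+w$ now be any weak solution satisfying \eqref{ei}, with $w(0)=0$, and fix $T'<T$. Put
$$
F=f(u+w)-f(u)-f'(u)w=2|w|^2u+\bar uw^2+|w|^2w .
$$
The two equations give
$$
\frac d{dt}\langle-\Delta u+f(u),w_\epsilon\rangle=\langle u_t,\ f'(u)w_\epsilon-(f'(u)w)_\epsilon-F_\epsilon\rangle .
$$
The commutator tends to zero boundedly in $H^1$, because $u$ is bounded and Lipschitz. Also
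$$
|\langle u_t,F_\epsilon\rangle|\le\|\nabla u\|_\infty\|\nabla F\|_1+\|u\|_\infty^3\|F\|_1\le CX,
\qquad X=\|w\|_{H^1}^2+\|w\|_4^4 .
$$
Convexity of the energy, \eqref{ei} and (ii) imply
$$
c\big(\|\nabla w\|_2^2+\|w\|_4^4\big)\le E(u+w)-E(u)-\langle-\Delta u+f(u),w\rangle\le C\int_0^tX .
$$
Furthermore,
$$
\frac d{dt}\|w\|_2^2\le C\int\big(|u|^2|w|^2+|u||w|^3\big)\le CX .
$$
By Gronwall's inequality $w=0$ on $[0,T']$. Weak continuity gives $w(T)=0$ as well. This proves (iv) and the theorem.

\section{Extensions}\label{S:ext}

We may continue $u$ past $T$ by applying the theorem of Ginibre and Velo to the datum $u(T)$. The result is a global weak solution whose energy is $1$ before time $T$ and less than $\varepsilon$ from then on. We make no claim of uniqueness after $T$. No mass is lost at $T$, since $u\in C([0,T];L^2)$.

Property (iv) also applies to approximation schemes. Suppose that a sequence of approximate solutions converges weakly, at each time, to a weak solution with datum $u(0)$ that satisfies \eqref{ei}. Then the limit is $u$ on $[0,T]$. If the energies of the approximations at time $T$ tend to $1$, the convergence at that time cannot be strong in $H^1\cap L^4$.

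Lastly, we explain the restrictions on the dimension and the power. With $d'$ confined variables in place of five, a core of energy one has width $\ell\approx|\xi|^{-2/(d'-2)}$. The conditions \eqref{scales} ask that $\ell|\xi|\to\infty$ and $\ell^2|\xi|\to0$, which forces $d'=5$. The resonant rectangles need two more variables. In dimensions $5$ and $6$ one would have to compress the waves along their directions of propagation as well, and we have not done this. The cubic power is used in Lemma \ref{L:res} and in \eqref{g}, where the passage of a packet through its focus costs only a logarithm. Whether the loss of energy can occur for Schwartz data remains open.

\begin{thebibliography}{99}

\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, J. Shi, \emph{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five}, arXiv:2609.23685.

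\bibitem{CDS} R. Carles, E. Dumas, C. Sparber, \emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal. 42 (2010), 489--518.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger equations}, Courant Lecture Notes 10, AMS, 2003.

\bibitem{Chen} Xi Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CHS} Xuwen Chen, J. Holmer, S. Shen, \emph{Uniqueness of global weak solutions for the defocusing energy-critical NLS}, arXiv:2611.14175.

\bibitem{Chr} M. Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

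\bibitem{GV} J. Ginibre, G. Velo, \emph{The global Cauchy problem for the non linear Schr\"odinger equation revisited}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985), 309--327.

\bibitem{Lions} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.

\bibitem{MM} M. Majdoub, N. Masmoudi, \emph{On uniqueness for supercritical nonlinear wave and Schr\"odinger equations}, arXiv:1301.4835.

\bibitem{Mer} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022), 247--413.

\bibitem{OAI} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing Schr\"odinger equation on the torus}, preprint, 2026, github.com/openai/math.

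\bibitem{RV} E. Ryckman, M. Visan, \emph{Global well-posedness and scattering for the defocusing energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$}, Amer. J. Math. 129 (2007), 1--60.

\bibitem{Sar} A. Sarychev, \emph{Controllability of the cubic Schroedinger equation via a low-dimensional source term}, arXiv:1105.1728.

\bibitem{Seg} I. E. Segal, \emph{The global Cauchy problem for a relativistic scalar field with power interaction}, Bull. Soc. Math. France 91 (1963), 129--135.

\bibitem{Shn} A. Shnirelman, \emph{On the nonuniqueness of weak solution of the Euler equation}, Comm. Pure Appl. Math. 50 (1997), 1261--1286.

\bibitem{Str} M. Struwe, \emph{On uniqueness and stability for supercritical nonlinear wave and Schr\"odinger equations}, Int. Math. Res. Not. 2006, Art. ID 76737.

\bibitem{Tao} T. Tao, \emph{Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger system}, Anal. PDE 11 (2018), 383--438.

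\end{thebibliography}

\end{document}
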